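# Conformal symmetry, residual entropy and maximal chaos in the Sachdev–Ye–Kitaev model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the three basic low-temperature predictions for the SYK model, for every even interaction order $q\ge4$. The two-point function becomes conformal, with scaling dimension $1/q$. The entropy per fermion tends to an explicit positive constant at zero temperature. The out-of-time-order correlator obeys the ladder equation and grows exponentially at every temperature, with a Lyapunov exponent that saturates the chaos bound as $\beta\to\infty$.

## 1. Results

Fix an even $q\ge4$. For even $N$, let $\chi_1,\dots,\chi_N$ be Hermitian matrices of size $2^{N/2}$ with $\{\chi_i,\chi_j\}=\delta_{ij}$. Write $\chi_A$ for the ordered product over $A\subset\{1,\dots,N\}$. The SYK Hamiltonian is
$$H=i^{q/2}\gamma\sum_{|A|=q}J_A\chi_A,\qquad \gamma^2=\frac{(q-1)!}{N^{q-1}},$$
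where the $J_A$ are independent standard Gaussians. Put $\rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$ and $X(t)=e^{itH}Xe^{-itH}$. We study the two-point function, the entropy, and the regularized out-of-time-order correlator:
$$G_N(\tau)=\frac1N\sum_i\operatorname{Tr}[\rho\,\chi_i(-i\tau)\chi_i],\qquad S_N=-\operatorname{Tr}\rho\log\rho,$$
$$F_N(t,t')=\frac1N\sum_{i,j}\operatorname{Tr}\big[\rho^{1/2}\{\chi_i(t),\chi_j\}\rho^{1/2}\{\chi_i(t'),\chi_j\}\big].$$
Let $G_\beta$ be the solution of the Schwinger–Dyson equation (Section 2), and set
$$\Delta=\frac1q,\qquad a=\frac12-\Delta,\qquad b=\Big(\frac{a\tan\pi\Delta}{\pi}\Big)^{1/q}.$$

**Theorem 1 (conformal limit).**

(a) For fixed $\beta$ and $0\le\operatorname{Re}\tau\le\beta$, $G_N(\tau)\to G_\beta(\tau)$ in probability.

(b) For real $\tau$, as $\min(\tau,\beta-\tau)\to\infty$,
$$G_\beta(\tau)=(b+o(1))\Big(\frac{\pi}{\beta\sin(\pi\tau/\beta)}\Big)^{2\Delta}.$$

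**Theorem 2 (residual entropy).** The limit in probability $s(\beta)=\lim_N S_N/N$ satisfies
$$\lim_{\beta\to\infty}s(\beta)=S_0:=\int_0^{a}\pi x\cot(\pi x)\,dx>0.$$
Let $\mathcal N(\delta)$ count the eigenvalues of $H$ within $\delta N$ of the smallest one. For each $\varepsilon>0$ and each sufficiently small $\delta>0$, we have $|N^{-1}\log\mathcal N(\delta)-S_0|\le\varepsilon$ with probability tending to one.

For $q=4$, $S_0\approx0.2324$.

**Theorem 3 (maximal chaos).** Put $R(t)=2\operatorname{Re}G_\beta(it)$ and $W(t)=G_\beta(\beta/2+it)$.

(a) For every $\beta>0$ and $t,t'\ge0$, $F_N(t,t')$ converges in $L^1$ to $F(t,t')$, where $F$ is the unique continuous solution of
$$F(t,t')=R(t)R(t')+(q-1)\int_0^t\!\!\int_0^{t'}R(t-s)R(t'-s')W(s-s')^{q-2}F(s,s')\,ds'\,ds.\tag{1.1}$$

(b) For every $\beta>0$ there are $\lambda_L\in(0,2\pi/\beta)$ and $c,\varepsilon>0$ such that $F(t,t)=ce^{\lambda_Lt}(1+O(e^{-\varepsilon t}))$ as $t\to\infty$.

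(c) $\beta\lambda_L\to2\pi$ as $\beta\to\infty$.

In all statements $N\to\infty$ is taken first. We do not treat $\beta$ of order $N$ or times of order $\log N$.

### Previous work

These statements were predicted in the physics literature. The conformal form is due to Sachdev–Ye [SY] and Parcollet–Georges [PG]. The entropy is due to Georges–Parcollet–Sachdev [GPS] and Kitaev [K], and maximal chaos to Kitaev [K]; see Maldacena–Stanford [MS]. The bound $2\pi/\beta$ is that of Maldacena–Shenker–Stanford [MSS]. The derivations use formal large-$N$ expansions and a conformal ansatz. Gurau [Gu] checked rigorously that a regularized ansatz solves the low-frequency equation. This does not show that the true solution approaches it.

The strongest rigorous thermodynamic result is due to He [He], following the high-temperature result [GPSZ]. He identifies the free energy at every fixed $\beta$ and the ground-state energy density; see also [BKM]. This gives $N^{-1}\log\operatorname{Tr}e^{-\beta H}$ up to $o(\beta)$ at large $\beta$, whereas $S_0$ is the term of order one. The introduction of [BC] can be read as attributing the conformal form to [He], but the current version of [He] contains no such statement.

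For the dynamics, Lucas [L] bounded operator growth from above at infinite temperature. Ma–Li–Deng [MLD] proved logarithmic lower bounds on the scrambling time at every fixed temperature. Our upper bound on $\lambda_L$ is a result of this kind.

To our knowledge, the conformal asymptotics, the positivity and value of $S_0$, the limit (1.1), and all lower bounds on $\lambda_L$ are new as theorems.

### Method

There are two main ideas. The first is a monotonicity formula across scales, which forces the zero-temperature solution to be a power law (Section 3). The second is to write $F_N$ as a derivative of a bounded correlator and control it by Bernstein's inequality. This reduces the $1/N$ analysis at all times to Taylor coefficients at time zero (Section 7). Apart from classical analysis, the only external inputs are (H1)–(H3) and (6.2) below.

## 2. The Schwinger–Dyson equation

Let
$$D_E(\tau)=\frac{\cosh E(\beta/2-\tau)}{2\cosh(\beta E/2)},\qquad\text{and }D_E(\tau)=\tfrac12e^{-|E|\tau}\text{ if }\beta=\infty.$$
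For an even probability measure $\mu$ on $\mathbb R$, put $G=\int D_E\,d\mu$. Then $G^{q-1}=\int D_E\,d\nu$ for an even measure $\nu$ of mass $2^{2-q}$. For finite $\beta$,
$$\nu=2\cosh(\beta E/2)\,w^{*(q-1)},\qquad w:=\frac{\mu}{2\cosh(\beta E/2)}.\tag{2.1}$$
For $\operatorname{Re}z>0$ define
$$u(z)=\int\frac{z\,d\mu(E)}{z^2+E^2}=\int\frac{d\mu(E)}{z+iE},\qquad \sigma(z)=\int\frac{z\,d\nu(E)}{z^2+E^2}.$$
The Schwinger–Dyson equation is
$$1/u(z)=z+\sigma(z).\tag{2.2}$$
We use the following results of He [He, Lemmas 2.4, 3.5, 5.2, Theorem 1.1(i), Remark 3.7].

**(H1)** For finite $\beta$, exactly one $\mu$ satisfies (2.2) at all $\omega_k=(2k+1)\pi/\beta$, $k\ge0$. This defines $G_\beta$. With the convention $G(-\tau)=-G(\tau)$, an equivalent form of the equation is $G'(\tau)=\int_0^\beta G(\tau-s)^{q-1}G(s)\,ds$.

**(H2)** $N^{-1}\mathbb E\log\operatorname{Tr}e^{-\beta H}$ converges to
$$p(\beta)=\tfrac12\log2+\sum_{k\ge0}\log\Big(1+\frac{\sigma(\omega_k)}{\omega_k}\Big)-\frac{q-1}{2q}\,\beta\int_0^\beta G_\beta^q,$$
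and $p'(\beta)=q^{-1}\int_0^\beta G_\beta^q$.

**(H3)** For $\beta=\infty$, some $\mu$ satisfies (2.2) for all $z>0$. We fix one and call the resulting function $G_\infty$.

A holomorphic function of polynomial growth in a right half-plane that vanishes along a real arithmetic progression is zero. Hence (2.2) holds for all $\operatorname{Re}z>0$. In Sections 2–5, constants depend only on $q$.

**Lemma 2.1.** For $0<\beta\le\infty$ and $0<\tau\le\beta/2$, we have $G(\tau)\le\tau^{-2\Delta}$. For $x>2/\beta$,
$$\mu[-x,x]\le Cx^{2\Delta},\quad \nu[-x,x]\le Cx^{2-2\Delta},\quad u(x)\le Cx^{-2a},\quad\sigma(x)\le Cx^{2a}.$$

*Proof.* With $z=1/\tau$ we have $D_E(\tau)\le e^{-|E|\tau}\le z^2/(z^2+E^2)$. Therefore $G(\tau)^q\le z^2u(z)\sigma(z)\le z^2$. The bounds on $\mu$ and $\nu$ follow from $D_E(1/x)\ge\frac12e^{-|E|/x}$. Dyadic decomposition gives the remaining two. ∎

## 3. Scale invariance at zero temperature

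For $0<x<1$ put $c_x=\pi/(\Gamma(2x)\sin\pi x)$. The reflection formula gives
$$b^qc_\Delta c_{1-\Delta}=1.\tag{3.1}$$

**Proposition 3.1.** For $\beta=\infty$, $\tau^{2\Delta}G(\tau)\to b$ as $\tau\to\infty$, and $z^{2a}u(z)\to bc_\Delta$ as $z\downarrow0$.

*Proof.* Push $\mu,\nu$ forward under $E\mapsto|E|$, so that $\nu=2^{2-q}\mu^{*(q-1)}$. By Lemma 2.1, neither measure has an atom at $0$.

**Step 1: $u$ is decreasing.** We have $u^{-2}=z/u+\sigma/u$, and $z/u$ increases. It suffices to show that $\sigma/u$ is nondecreasing. Its derivative has the sign of
$$\iint\frac{(E'^2-E^2)\,d\mu(E)\,d\nu(E')}{(z^2+E^2)^2(z^2+E'^2)^2}=\frac{2^{2-q}}q\int\sum_{i=1}^qf(E_i)\,d\mu^{\otimes q},$$
where, with $T=\sum_iE_i$ and $y=T-x$,
$$f(x)=\frac{T(y-x)}{(z^2+x^2)^2(z^2+y^2)^2}.$$
The function $f$ is positive on $(0,T/2)$, and $f(T-x)=-f(x)$. On $(0,T/2)$,
$$\frac{d}{dx}\log\frac{f(x)}x\le-\frac1x-\frac2{y-x}+\frac4y\le0,$$
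so $f$ is subadditive there. At most one $E_i$ exceeds $T/2$. If $E_1$ does, then $\sum_{i\ge2}f(E_i)\ge f(T-E_1)=-f(E_1)$. Thus the integrand is nonnegative.

**Step 2: a dilation identity.** Write $z=e^t$, $\tau=e^{-t}$ and $U(t)=u(z)$. Define
$$MU(t)=U(t)-\frac12\int_0^\infty\frac{U(t+s)+U(t-s)-2U(t)}{\sinh^2s}\,ds.$$
The Fourier multiplier of $M$ is $\frac{\pi k}2\coth\frac{\pi k}2$, so $M\operatorname{sech}=\frac\pi2\operatorname{sech}^2$. Since $z/(z^2+E^2)=\operatorname{sech}(t-\log E)/(2E)$, we obtain
$$MU=\int\frac{\pi Ez^2}{(z^2+E^2)^2}\,d\mu,\qquad |U'|,|U''|\le U,\qquad |MU|,|(MU)'|\le\pi U.$$
Let $I$ range over bounded intervals in $(-\infty,0]$. Write $\simeq$ for equality up to a term bounded uniformly in $I$. We claim that
$$\int_I\frac{(\partial_t+2a)MU}{U}\,dt\simeq0.\tag{3.2}$$

Put $j_1=\sigma(z)(\partial_t+2a)MU$ and $j_2=\pi^2\tau^2G^{q-1}(\tau G'+2\Delta G)$. Then
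$$j_1+j_2=\iint z^{-2}K(E/z,E'/z)\,d\mu(E)\,d\nu(E'),$$
where
$$K=(x\partial_x+2\Delta)K_0,\qquad K_0(x,y)=\frac{\pi^2}4e^{-x-y}-\frac{\pi x}{(1+x^2)^2(1+y^2)}.$$
Both terms of $K_0(rx,ry)$ have integral $\pi^2/(4(x+y)^2)$ against $r\,dr$ on $(0,\infty)$. For the second term this follows by differentiating in $x$ the identity
$$\int_0^\infty\frac{z^2\,dz}{(z^2+x^2)(z^2+y^2)}=\frac\pi{2(x+y)}.$$
Consequently
$$K_1(x,y):=\int_1^\infty K(rx,ry)\,r\,dr=-\int_0^1K(rx,ry)\,r\,dr.$$
We have $|K|\le C(1+x)^{-3}(1+y)^{-2}$. Use the second expression when $x,y\le1$ and the first otherwise. This gives
$$|K_1(x,y)|\le Cx^{-\Delta}(1+x)^{-2}(1+y)^{-2}.$$
The function $\iint z^{-2}K_1(E/z,E'/z)\,d\mu\,d\nu$ is a primitive in $t$ of $j_1+j_2$, and it is bounded by Lemma 2.1. The function $j_2=-\frac{\pi^2}q\partial_t(\tau^2G^q)$ also has a bounded primitive. Hence $\int_Ij_1\simeq0$. Since $\sigma=1/U-z$ and $zU\le Ce^{2\Delta t}$, (3.2) follows.

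**Step 3: the monotonicity formula.** Set $v=\log U+2at$. It is Lipschitz, and it is bounded on $t\le0$ by Lemma 2.1 and (2.2). By Step 1,
$$d=d(t,s):=\log U(t+s)-\log U(t)\in[-s,0]\qquad(s\ge0).$$
The integrand of (3.2) equals $(MU/U)'+v'\,MU/U$, and $\int_Iv'\simeq0$. Therefore
$$\int_0^\infty\frac{ds}{\sinh^2s}\int_Iv'(t)\big[(e^{d(t,s)}-1)+(e^{-d(t-s,s)}-1)\big]dt\simeq0.$$
Shift $t$ by $s$ in the second summand. This changes the inner integral by $O(s(e^s-1))$, which is integrable against $ds/\sinh^2s$. We have $v'(t+s)=\partial_sd+2a$ and $v'(t)=v'(t+s)-\partial_td$, so the new integrand is
$$2(\partial_sd+2a)(\cosh d-1)-\partial_t(e^d-1-d).$$
The last term has a bounded contribution. Integrating the first by parts in $s$ gives
$$\int_I\int_0^\infty\frac{\Psi_s(d)}{\sinh^2s}\,ds\,dt\simeq0,\qquad \Psi_s(d)=a(\cosh d-1)+(\sinh d-d)\coth s.$$

Let $d_0=-2as$. Since $\partial_sd_0+2a=0$, the same integration by parts gives $\int_0^\infty\Psi_s(d_0)\,ds/\sinh^2s=0$. Moreover,
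$$\int_I(d-d_0)\,dt=\int_I(v(t+s)-v(t))\,dt=O(s+s^2),\qquad\Psi_s'(d_0)=O(se^s).$$
Thus the gap to the tangent line, $\Theta_s(d)=\Psi_s(d_0)+\Psi_s'(d_0)(d-d_0)-\Psi_s(d)$, satisfies
$$\int_I\int_0^\infty\frac{\Theta_s(d(t,s))}{\sinh^2s}\,ds\,dt\simeq0.\tag{3.3}$$

This gap has a sign. Up to an affine function, $\Psi_s(d)=A\sinh(d+\delta)$, where $A>0$ and $\tanh\delta=a\tanh s\le\tanh(as)$. Hence $0<\delta\le as$, and $x_0:=d_0+\delta\le-\delta$. For $d\le0$ we have $d+\delta\le|x_0|$, and so
$$\Theta_s(d)=A\int_{x_0}^{d+\delta}(\cosh x_0-\cosh r)\,dr\ge0,$$
with equality only at $d=d_0$. The integral in (3.3) therefore converges over all $t\le0$. It follows that every locally uniform limit of translates $v(\cdot+t_n)$ with $t_n\to-\infty$ is constant.

**Step 4: the amplitude.** Let $z_n\to0$. By Step 3, Arzelà–Ascoli and (2.2), along a subsequence
$$z_n^{2a}u(z_nz)\to c_*z^{-2a},\qquad z_n^{-2a}\sigma(z_nz)\to z^{2a}/c_*$$
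for some $c_*>0$. Lemma 2.1 gives compactness and uniform tail bounds for the rescaled measures. By uniqueness of Stieltjes transforms, they converge to power laws.

The measure $2E^{2x-1}dE/\Gamma(2x)$ corresponds to $G=\tau^{-2x}$ and $u=c_xz^{2x-1}$. Hence $z_n^{-2\Delta}G(\tau/z_n)\to b_*\tau^{-2\Delta}$, where $b_*c_\Delta=c_*$ and $b_*^{q-1}c_{1-\Delta}=1/c_*$. By (3.1), $b_*=b$. ∎

## 4. The conformal limit at positive temperature

Put $L=\beta/2\pi$ and $\epsilon=L^{-2\Delta}$, and rescale:
$$g(\theta)=L^{2\Delta}G_\beta(L\theta),\quad\tilde\mu=L^{2\Delta}\mu(\cdot/L),\quad\tilde u(z)=L^{-2a}u(z/L),\quad\tilde\sigma(z)=L^{2a}\sigma(z/L).$$
Then $1/\tilde u=\epsilon z+\tilde\sigma$. Let $z_k=k+\frac12$ for $k\ge0$. For $f$ on $(0,\pi)$ write $f_k=2\int_0^\pi f\sin(z_k\theta)\,d\theta$. Parseval's identity is $\sum f_kh_k=2\pi\int_0^\pi fh$. We have $g_k=\tilde u(z_k)$ and $(g^{q-1})_k=\tilde\sigma(z_k)$.

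Define
$$g_c(\theta)=b\Big(2\sin\frac\theta2\Big)^{-2\Delta},\qquad u_c(z)=bc_\Delta\frac{\Gamma(z+\Delta)}{\Gamma(z+1-\Delta)}.$$
The classical beta integral gives $((2\sin\frac\theta2)^{-2x})_k=c_x\Gamma(z_k+x)/\Gamma(z_k+1-x)$ for $0<x<1$. By (3.1), $(g_c)_k=u_c(z_k)$ and $(g_c^{q-1})_k=1/u_c(z_k)$.

**Proposition 4.1.** As $\beta\to\infty$, $\tilde\mu$ converges vaguely, $g\to g_c$ locally uniformly in $0<\operatorname{Re}\theta<2\pi$, and $\tilde u\to u_c$ locally uniformly in $\operatorname{Re}z>0$.

*Proof.* We use the Parseval monotonicity of [He, Lemma 3.6] twice.

First rescale the zero-temperature solution with the same $L$, obtaining $g_\infty,\tilde u_\infty,\tilde\sigma_\infty$. For $E\ge0$,
$$\frac{\cosh E(\pi-\theta)}{2\cosh\pi E}-\frac{e^{-E\theta}}2=\frac{\sinh E\theta}{1+e^{2\pi E}}.$$
By Lemma 2.1 there are therefore functions $0\le r_1,r_2\le C\theta$ on $(0,\pi)$ with
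$$(g_\infty+r_1)_k=\tilde u_\infty(z_k),\qquad(g_\infty^{q-1}+r_2)_k=\tilde\sigma_\infty(z_k).$$
Since $\tilde\sigma-\tilde\sigma_\infty=1/\tilde u-1/\tilde u_\infty$, Parseval's identity gives
$$2\pi\int_0^\pi(g-g_\infty-r_1)(g^{q-1}-g_\infty^{q-1}-r_2)=-\sum_k\frac{(\tilde u-\tilde u_\infty)^2}{\tilde u\,\tilde u_\infty}(z_k).$$
The terms containing $r_1$ or $r_2$ are bounded, because $g,g_\infty\le\theta^{-2\Delta}$. Hence, uniformly in $\beta$,
$$\int_0^\pi(g-g_\infty)^2g_\infty^{q-2}\,d\theta+\sum_kz_k^{4a}(\tilde u-\tilde u_\infty)^2(z_k)\le C.\tag{4.1}$$

Since $\tilde\mu[-x,x]\le C(1+x)^{2\Delta}$, every sequence $\beta\to\infty$ has a subsequence along which $\tilde\mu$, $g$ and $\tilde u$ converge in the stated senses. Let $g_*$ be the limit of $g$. Dominated convergence gives $(g_*)_k(g_*^{q-1})_k=1$.

Put $f=g_*-g_c$ and $h=g_*^{q-1}-g_c^{q-1}$. Proposition 3.1 gives $\tilde u_\infty(z)\to bc_\Delta z^{-2a}$, while $u_c(z)=bc_\Delta z^{-2a}(1+O(z^{-2}))$. By (4.1) and Fatou's lemma, $\sum z_k^{4a}f_k^2<\infty$.

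For finite sine sums $\varphi$, interpolation between Parseval's identity and Hardy's inequality gives
$$\int_0^\pi\theta^{-4a}\varphi^2\le C\sum z_k^{4a}\varphi_k^2.$$
So the sine series of $f$ converges in $L^2(\theta^{-4a}d\theta)$. Also $|h|\le C\theta^{-4a}|f|$, so $h\in L^2(\theta^{4a}d\theta)$. We may therefore apply Parseval's identity again:
$$0\le2\pi\int_0^\pi fh=-\sum_k\frac{f_k^2}{(g_*)_k(g_c)_k}.$$
Thus $g_*=g_c$, which also determines the limit of $\tilde\mu$. The limit of $\tilde u$ has polynomial growth in $\operatorname{Re}z\ge\frac14$ and agrees with $u_c$ at every $z_k$, so it equals $u_c$. ∎

*Proof of Theorem 1(b).* By symmetry take $\tau\le\beta/2$. Passing to a subsequence, assume that $\theta_0=\tau/L$ converges. If the limit is positive, apply Proposition 4.1.

Otherwise $\theta_0\to0$. Proposition 3.1 gives $g_\infty(\theta)\sim b\theta^{-2\Delta}$ uniformly on $[\theta_0/2,2\theta_0]$. By (4.1),
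$$\int_{1/2}^2\Big(\frac g{g_\infty}(\theta_0x)-1\Big)^2dx\le C\theta_0\to0.$$
Since $g$ is monotone on $(0,\pi)$, it follows that $\theta_0^{2\Delta}g(\theta_0)\to b$. ∎

## 5. The residual entropy

By (H2), concentration (see (6.3)) and convexity in $\beta$, $S_N/N\to s(\beta)=p-\beta p'$ in probability. Put $x(z)=\epsilon z\tilde u(z)$ and $\phi=x-1-\log x$. Since $1-x=\tilde u\tilde\sigma$, we have $\sum_k(1-x(z_k))=2\pi\int_0^\pi g^q$. Thus (H2) gives
$$s(\beta)=\tfrac12\log2+\sum_k\phi(z_k)-\frac{2\pi}q\int_0^\pi g^q.\tag{5.1}$$
The last two terms diverge as $\beta\to\infty$. We cancel the divergence exactly. The identity we use corresponds to differentiating in temperature at fixed spectral measure, a device from many-body theory (see [CPR]).

**Step 1: cancellation.** Define
$$h(\theta)=-\int\frac{\pi E\sinh E\theta}{2\cosh^2\pi E}\,d\tilde\mu(E),$$
so that $|h|\le C\theta$ on $(0,\pi)$. Applying $E\partial_E$ to the kernel in the representation of $g$ produces $\theta g'+h$. Hence
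$$(\theta g'+h)_k=-(z\tilde u)'(z_k).\tag{5.2}$$
A direct calculation gives $z\phi'=-\tilde\sigma\,(z\tilde u)'$. By Parseval's identity and integration by parts,
$$\sum_kz_k\phi'(z_k)=B-\frac{2\pi}q\int_0^\pi g^q,\qquad B:=\frac{2\pi^2}qg(\pi)^q+2\pi\int_0^\pi g^{q-1}h.$$
For fixed $\beta$, $z\phi$ vanishes at $0$ and at $\infty$. So (5.1) becomes
$$s(\beta)=\tfrac12\log2+\sum_k\Big\{(z\phi)'(z_k)-\big[z\phi\big]_k^{k+1}\Big\}-B.\tag{5.3}$$

**Step 2: the limit.** We have $|x|\le|z|/\operatorname{Re}z$ and $|\arg x|<\pi$. So $\operatorname{Im}\phi$ is bounded in the sector $|\arg z|<\pi/4$, uniformly in $\beta$. It follows that $|\phi^{(n)}(z)|\le C_nz^{-n}$ for $n\ge1$ and $z>0$. By the midpoint rule, the $k$th summand in (5.3) is $O(k^{-2})$.

The summands do not change when a constant is added to $\phi$. Modulo constants, Proposition 4.1 gives $\phi\to\ell-\log z$, where
$$\ell(z)=\log\frac{\Gamma(z+1-\Delta)}{\Gamma(z+\Delta)}=2a\log z+O(z^{-2}),\qquad z\ell'(z)=2a+O(z^{-2}).$$
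By dominated convergence we may pass to the limit in every term of (5.3). Write $h_c,B_c$ for the limits of $h,B$.

Put $m=\theta g_c'+2\Delta g_c+h_c$. Since
$$\int_0^\pi g_c^{q-1}(\theta g_c'+2\Delta g_c)=\frac1q\Big[\theta g_c^q-\frac{b^q}2\cot\frac\theta2\Big]_0^\pi=\frac\pi qg_c(\pi)^q,$$
we have $B_c=2\pi\int_0^\pi g_c^{q-1}m$. Identity (5.2), applied to the limiting measure, gives $m_k=u_c(z_k)(z_k\ell'(z_k)-2a)$. Thus $\sum z_k|m_k|<\infty$. As $\theta g_c^{q-1}$ is integrable, we may integrate the sine series of $m$ term by term:
$$B_c=\sum_k(z_k\ell'(z_k)-2a).$$
Stirling's formula gives $\sum_{k<n}(\log z_k+1)-n\log n\to\frac12\log2$. Inserting these facts in (5.3) yields
$$\lim_{\beta\to\infty}s(\beta)=\lim_{n\to\infty}\Big[\sum_{k<n}\ell(z_k)-2a(n\log n-n)\Big].$$

Let $\psi=\Gamma'/\Gamma$. Then $\ell(z_k)=\int_0^a[\psi(k+1+r)+\psi(k+1-r)]\,dr$. Use the identities
$$\psi(y+1)=(y+1)\psi(y+1)-y\psi(y)-1,\qquad\psi(-r)-\psi(r)=\pi\cot\pi r+1/r.$$
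Together with $y\psi(y)=y\log y-\frac12+O(1/y)$, they give
$$\sum_{k<n}[\psi(k+1+r)+\psi(k+1-r)]=2(n\log n-n)+\pi r\cot\pi r+O(1/n).$$
Hence $s(\beta)\to S_0$.

**Step 3: counting states.** Let $E_0$ be the smallest eigenvalue of $H$. Then
$$S_N=\beta\operatorname{Tr}\rho(H-E_0)+\log\operatorname{Tr}e^{-\beta(H-E_0)}\le N,$$
and both terms are nonnegative. The second term is at least $\log\mathcal N(\delta)-\beta\delta N$. The bound on the first shows that the Gibbs weight above $E_0+\delta N$ is at most $1/(\beta\delta)$. Therefore
$$S_N-\log2-\frac N{\beta\delta}\le\log\mathcal N(\delta)\le S_N+\beta\delta N.$$
Let $N\to\infty$. In the lower bound, then let $\beta\to\infty$. In the upper bound, choose $\beta$ large and then $\delta$ small. This proves Theorem 2. ∎

## 6. Correlation functions at large $N$

From now on constants may depend on $\beta$. Adjoin $N$ further Majorana matrices $\eta_j$, normalized like the $\chi_i$ and anticommuting with them. Let $\operatorname{tr}$ be the normalized trace, and put
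$$Z=\operatorname{tr}e^{-\beta H},\quad y=\frac{e^{-\beta H/2}}{\sqrt{\mathbb EZ}},\quad\Phi(X)=\mathbb E\operatorname{tr}(y^2X),\quad\langle X,Y\rangle=\mathbb E\operatorname{tr}(yX^*yY).$$
The law of $H$ is invariant under orthogonal transformations of the $\chi_i$, in particular under permutations.

### 6.1 Two basic estimates

A *contour trace* of length at most $\Lambda$ is a function of $J$ of the form
$$f=\operatorname{tr}(M_1e^{-z_1H}\cdots M_re^{-z_rH})/\mathbb EZ,$$
where the $M_l$ are deterministic contractions, $\operatorname{Re}z_l\ge0$, $\sum\operatorname{Re}z_l=\beta$ and $\sum|z_l|\le\Lambda$. Write $\partial_A=\partial/\partial J_A$. Duhamel's formula and Hölder's inequality give
$$|\partial_{A_1}\cdots\partial_{A_n}f|\le(\gamma\Lambda)^nZ/\mathbb EZ.\tag{6.1}$$
They also give $\partial_Af=\gamma\operatorname{tr}(K\chi_A)$, with $K$ independent of $A$ and $\operatorname{tr}|K|\le\Lambda Z/\mathbb EZ$.

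The commutation-index bound of Anschuetz–Chen–Kiani–King [ACKK] states that
$$\sum_{|A|=q}|\operatorname{tr}(K\chi_A)|^2\le C_qN^{q/2}(\operatorname{tr}|K|)^2\tag{6.2}$$
for $K\ge0$. It extends to all $K$ by decomposition into four positive parts. In particular, $\log Z$ has Lipschitz constant $O(N^{1/2-q/4})$. Gaussian concentration and the Poincaré inequality give
$$(Z/\mathbb EZ)^{\pm1}\to1\ \text{in }L^2,\qquad\operatorname{Var}f\le C\Lambda^2N^{1-q/2}.\tag{6.3}$$

Fix a finite set $I$ of indices, called roots. An *$I$-sequence* is a sequence $\mathbf A=(A_1,\dots,A_n)$ of $q$-sets in which each $A_m$ meets $V_{m-1}=I\cup A_1\cup\dots\cup A_{m-1}$. Put $J_{\mathbf A}=\prod_mJ_{A_m}$.

Call $\mathbf A$ *tree-like* if no set occurs more than twice, and each $A_m$ at its first occurrence meets $V_{m-1}$ in exactly one point. In that case the incidence graph of indices and distinct sets is a forest with one root in each component.

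**Lemma 6.1.** Let $f_{\mathbf A}$ be smooth functions whose derivatives grow at most exponentially. Suppose that, for every $r\ge0$, each derivative of order $r$ has expectation at most $(\gamma\Lambda)^r$ in modulus. Then the sum over $I$-sequences of length $n$ satisfies
$$\sum_{\mathbf A}\gamma^n|\mathbb EJ_{\mathbf A}f_{\mathbf A}|\le C^nn!,\qquad C=C(q,|I|,\Lambda).$$
For fixed $n$, the sequences that are not tree-like contribute $O(1/N)$.

*Proof.* Gaussian integration by parts gives a sum over partial matchings of the $n$ positions. Matched positions carry equal sets. A pair has weight $\gamma^2$, and an unmatched position has weight $\gamma^2\Lambda$.

Build the sequence and the matching from left to right. Position $m$ can close an earlier pair in at most $m$ ways. Otherwise there are at most $(|I|+qm)N^{q-1}$ choices of $A_m$, of total weight at most $Cm$. This proves the first bound.

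If $\mathbf A$ is not tree-like, some non-closing position has $|A_m\cap V_{m-1}|\ge2$. That position has only $O(N^{q-2})$ choices. ∎

By (6.1) and (6.3), the lemma applies, up to a constant factor, to contour traces and to products of two of them.

### 6.2 Local operators

Let $\mathfrak A_I$ consist of the families, indexed by $N$, of the form
$$X=\sum_{n\le n_0}\gamma^n\sum_{\mathbf A=(A_1,\dots,A_n)}J_{\mathbf A}c_{\mathbf A}.$$
Here $\mathbf A$ runs over $I$-sequences, and $c_{\mathbf A}$ is a deterministic polynomial in the $\chi_j,\eta_j$ with $j\in V_n$. Both $n_0$ and the norms $\|c_{\mathbf A}\|$ are bounded uniformly in $N$.

Concatenation of sequences makes $\mathfrak A_I$ a $*$-algebra. It is preserved by the derivations
$$\mathcal L=i[H,\cdot\,],\qquad\nabla=[Q,\cdot\,],\qquad Q=\sum_j\eta_j\chi_j.$$
For an odd polynomial $X$ in the $\chi$'s, $\nabla X=\sum_j\eta_j\{\chi_j,X\}$. By Lemma 6.1, $\Phi(X)=O(1)$ for each $X\in\mathfrak A:=\bigcup_I\mathfrak A_I$.

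Write $X\approx0$ if $\Phi(X^*X)\to0$. Such elements form a left ideal, by Cauchy–Schwarz. Splitting matrix elements according to whether their energy difference exceeds $E$ gives
$$\Phi(XX^*)\le e^{\beta E}\Phi(X^*X)+E^{-2}\Phi(\mathcal LX\,\mathcal LX^*).$$
So this ideal is closed under adjoints and is two-sided. Since $\langle X,X\rangle^2\le\Phi(X^*X)\Phi(XX^*)$, its elements can also be dropped inside $\langle\cdot,\cdot\rangle$.

If $X\in\mathfrak A_I$ and $Y\in\mathfrak A_{I'}$ have definite parity and $I\cap I'=\emptyset$, then
$$XY\approx\pm YX,\tag{6.4}$$
with the minus sign exactly when both are odd. Indeed, a nonzero coefficient of the graded commutator requires the two sequences to share an index. This joins two roots, so the concatenation is not tree-like.

### 6.3 Factorization

Write $X[\tau]=e^{\tau H}Xe^{-\tau H}$. The *tube* is the set $\operatorname{Re}\tau_1\ge\dots\ge\operatorname{Re}\tau_r\ge\operatorname{Re}\tau_1-\beta$.

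**Proposition 6.2.** Suppose each index in $i_1,\dots,i_r$ occurs exactly twice, and let $\varpi$ be the resulting pairing. Then
$$\Phi(\chi_{i_1}[\tau_1]\cdots\chi_{i_r}[\tau_r])\to\operatorname{sgn}(\varpi)\prod_{\{k<l\}\in\varpi}G_\beta(\tau_k-\tau_l),$$
uniformly in a complex neighbourhood of each point of the tube. In particular, $G_\beta$ extends analytically past the closed strip.

*Proof.* We follow the de Finetti strategy for mean-field systems (compare [FSV]). By Lemma 6.1, derivatives of total order $n$ of the left side are bounded by $C^nn!$, locally uniformly on the tube. These entire functions are therefore bounded, uniformly in $N$, near each point of the tube. Pass to a subsequence along which all of them converge.

*Real times.* The limits at real times are determined by their Taylor coefficients at the origin. By (6.4), exchanging neighbouring fields with different indices changes only the sign. So all the limits are expressed by
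$$M_k=\lim\Phi\Big(\prod_{l\le k}\chi_l(s_l)\chi_l(t_l)\Big),$$
which is symmetric in the $k$ pairs.

We claim that $M_k$ depends only on the differences $s_l-t_l$. Cauchy–Schwarz in the eigenbasis of $H$, together with $\omega/(1-e^{-\beta\omega})\le C(1+\omega^2)$, gives
$$|\Phi(Y\mathcal LX)|^2\le C\,\Phi([X^*,[H,X]])\,\Phi(YY^*+\mathcal LY\mathcal LY^*).$$
Let $Y$ be a Taylor coefficient of the first $k-1$ pairs, and let $X_l$ be a fixed Taylor coefficient of $\chi_l(s)\chi_l(t)$. Let $X$ be the average of $X_l$ over $m$ indices $l\ge k$. By symmetry, $\Phi(Y\mathcal LX)=\Phi(Y\mathcal LX_k)$. By (6.4), the right side above is at most $C/m+o(1)$. Since $m$ is arbitrary, $(\partial_{s_k}+\partial_{t_k})M_k=0$.

As a function of the differences, $M_k$ is positive definite, because $M_k(\mathbf s-\mathbf t)=\lim\Phi(X_{\mathbf s}^*X_{\mathbf t})$ with $X_{\mathbf t}=\prod_l\chi_l(t_l)$. Thus the $2^kM_k$ are the characteristic functions of an exchangeable sequence. By de Finetti's theorem, there is a random measure $\mathsf m$ of mass $\frac12$ such that
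$$M_k(\mathbf t)=\mathbf E\prod_l\mathcal G(it_l),\qquad\mathcal G(\tau)=\int e^{-\tau E}\,d\mathsf m(E).$$

*Complex times.* The function $\lim\Phi(\chi_k[\tau]\cdots\chi_1[\tau]\chi_1\cdots\chi_k)$ continues $\mathbf E\,\mathcal G(\tau)^k$ analytically along $[0,\beta]$, where it is bounded by $2^{-k}$. The Laplace transform of a positive measure is singular at its abscissa of convergence. Hence $\mathbf E\,\mathcal G(\beta)^k\le2^{-k}$ for all $k$, and $|\mathcal G|\le\frac12$ on the closed strip almost surely. By analytic continuation from real times, the limit on the whole tube is $\operatorname{sgn}(\varpi)\,\mathbf E\prod\mathcal G(\tau_k-\tau_l)$.

*Identification.* Let $\mathcal T$ denote fermionic time ordering. Let $Y$ be a product of pairs $\chi_l[s_l]\chi_l[t_l]$, with distinct indices $l\ne1$ and distinct times in $(0,\beta)$. Put $\mathcal G(-\tau)=-\mathcal G(\tau)$ and $\mathcal Y=\prod\mathcal G(s_l-t_l)$. Cyclicity of the trace gives
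$$\Phi(\mathcal T\chi_1[\tau]\chi_1[0]Y)=\Phi(\mathcal T\chi_1[\beta]\chi_1[\tau]Y).$$
Thus $\mathbf E[(\mathcal G(\tau)-\mathcal G(\beta-\tau))\mathcal Y]=0$. The monomials $\mathcal Y$ span a dense set of functions of $\mathcal G$, so $\mathcal G(\tau)=\mathcal G(\beta-\tau)$ almost surely. Hence $\mathcal G$ is a probability mixture of the kernels $D_E$.

Now separate the index $1$:
$$H=H_0+i\chi_1\xi,\qquad\xi=\gamma\sum_{B}J_{1B}\hat\chi_B,\qquad\hat\chi_B=i^{q/2-1}\chi_B=\hat\chi_B^*.\tag{6.5}$$
Here $B$ runs over the $(q-1)$-sets not containing $1$, and $\gamma^2\#\{B\}\to1$. We have $[H,\chi_1]=-i\xi$. Integration by parts in $J_{1B}$ gives
$$\partial_\tau\Phi(\mathcal T\chi_1[\tau]\chi_1[0]Y)=\gamma^2\sum_B\int_0^\beta\Phi\big(\mathcal T\hat\chi_B[\tau]\hat\chi_B[s]\chi_1[s]\chi_1[0]Y\big)\,ds.$$
There are no jumps in $\tau$, since $\chi_1$ anticommutes with the fields in $Y$ at equal times. Only a fraction $O(1/N)$ of the sets $B$ meet the indices of $Y$. Integrate in $\tau$, take the limit, and use the density of the monomials again. We find that $\mathcal G$ almost surely solves the equation in (H1). Hence $\mathcal G=G_\beta$. ∎

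The case $r=2$, together with (6.3), proves Theorem 1(a).

## 7. The ladder equation

Put $\tilde F_N=(Z/\mathbb EZ)F_N$ and $\bar F_N=\mathbb E\tilde F_N$. Taking the trace over the $\eta$'s gives
$$\tilde F_N(t,t')=\frac2N\sum_i\operatorname{tr}\big[y\,(\nabla\chi_i(t))\,y\,(\nabla\chi_i(t'))\big].$$
In particular, $\bar F_N(t,t')=2\langle\nabla\chi_1(t),\nabla\chi_1(t')\rangle$ for real $t,t'$.

The next lemma is in the spirit of the polynomial method of [CGTV], and of the comparison between operator size and Krylov degree in [P].

**Lemma 7.1.** For each $T$ there is an open rectangle $\Omega\supset[-T,T]$ such that $\|\tilde F_N\|_{L^2}$ is bounded on compact subsets of $\Omega^2$, uniformly in $N$. Moreover, $\operatorname{Var}\tilde F_N\to0$ on $\Omega^2$.

*Proof.* For real $\theta$, the map $e^{\theta\nabla}$ is conjugation by the unitary $e^{\theta Q}$. It sends $\chi_j$ to $\chi_j\cos\theta+\eta_j\sin\theta$. Define
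$$\phi_N(\theta,\theta';t,t')=\frac2N\sum_i\operatorname{tr}\big[y\,e^{\theta\nabla}(\chi_i(t))\,y\,e^{\theta'\nabla}(\chi_i(t'))\big],$$
so that $\tilde F_N=\partial_\theta\partial_{\theta'}\phi_N|_{\theta=\theta'=0}$.

At real times, $\phi_N/2$ is an average of contour traces. Apply Lemma 6.1 to the squared modulus of each summand. It shows that time derivatives of total order $n$ have $L^2$ norm at most $C^{n+1}n!$ on $[-T,T]^2$, uniformly in $\theta,\theta',N$. Hence $\|\phi_N\|_{L^2}\le C$ on $\Omega^2$ for some rectangle $\Omega$.

Let $\varphi$ map the unit disc conformally onto $\Omega$, with $\varphi(0)=0$. Expand
$$\phi_N(\theta,\theta';\varphi(z),\varphi(z'))=\sum_{m,n}c_{mn}(\theta,\theta')z^mz'^n.$$
Cauchy's estimate gives $\|c_{mn}\|_{L^2}\le C$. The coefficient $c_{mn}$ involves only $\mathcal L^k\chi_i$ with $k\le m$ in the first slot and $k\le n$ in the second. It is therefore a trigonometric polynomial of degree at most $qm+1$ in $\theta$ and $qn+1$ in $\theta'$. By Bernstein's inequality,
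$$\|\partial_\theta\partial_{\theta'}c_{mn}\|_{L^2}\le C(qm+1)(qn+1).$$
Summing over $m,n$ proves the first claim.

By (6.3), $\operatorname{Var}\phi_N\to0$ at real times. Vitali's theorem then gives $\operatorname{Var}c_{mn}(\theta,\theta')\to0$. The derivative $\partial_\theta\partial_{\theta'}c_{mn}(0,0)$ is a fixed linear combination of finitely many values of $c_{mn}$, so its variance also tends to zero. Dominated convergence in $m,n$ finishes the proof. ∎

**Lemma 7.2.** As a formal power series in $t,t'$, $\bar F_N$ satisfies (1.1) up to an error each of whose coefficients tends to zero.

*Proof.* All identities below are identities between Taylor coefficients. The operator coefficients lie in $\mathfrak A$.

**Step 1: two consequences of factorization.** First,
$$\{\chi_1(s),\chi_1(t)\}\approx R(s-t).\tag{7.1}$$
To see this, let $a_{ij}$ be a fixed coefficient of $\{\chi_i(s),\chi_j(t)\}-R(s-t)\delta_{ij}$. The tensor $\Phi(a_{ij}a_{kl})$ is $O(N)$-invariant, so
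$$\Phi(a_{11}^2)=\Phi(a_{11}a_{22})+\Phi(a_{12}a_{12})+\Phi(a_{12}a_{21}).$$
The first term tends to zero by Proposition 6.2, and the other two by (6.4).

Second, let $X,Y$ be products of coefficients of $\chi_k(\cdot)$ and $\nabla\chi_k(\cdot)$ with indices $k\ne l$. Then
$$\langle X\chi_l(s),Y\chi_l(t)\rangle=W(s-t)\langle X,Y\rangle+o(1).\tag{7.2}$$
A coefficient of the difference equals $\mathbb E\operatorname{tr}(e_lX^*yY)$, where $e_l$ is a coefficient of $\chi_l(t)y\chi_l(s)-W(s-t)y$. By symmetry we may average $e_l$ over $m$ indices not used in $X,Y$. We have $\mathbb E\operatorname{tr}(e_l^*e_l)=O(1)$, and Proposition 6.2 gives $\mathbb E\operatorname{tr}(e_l^*e_{l'})\to0$ for $l\ne l'$. Also
$$\mathbb E\operatorname{tr}|X^*yY|^2=\langle XX^*,YY^*\rangle=O(1).$$
Cauchy–Schwarz bounds the difference by $Cm^{-1/2}+o(1)$, which proves (7.2).

**Step 2: removing one index.** Use (6.5). Write $X^0(t)=e^{itH_0}Xe^{-itH_0}$ and $\zeta(s)=\nabla\xi^0(s)$. Then $\zeta$ anticommutes with $\chi_1$. We claim that
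$$\{\zeta(s),\xi^0(s')\}\approx0.\tag{7.3}$$

The squared norm of a coefficient is a sum over four sequences. Each starts with a set containing $1$ and continues with sets avoiding $1$. The two sequences within an anticommutator must share an index other than $1$. The two sequences carrying an $\eta$ must also share such an index, because $\operatorname{tr}\eta_j\eta_k=0$ for $j\ne k$.

Thus the four initial sets are joined by paths avoiding the index $1$. In a forest they would all coincide, and one set would occur four times. So no contributing sequence is tree-like, and (7.3) follows.

The unitary $U(t)=e^{itH_0}e^{-itH}$ satisfies $U'=\chi_1\xi^0(t)U$, and $\chi_1(t)=U^*\chi_1U$. The coefficients of $U$ are even polynomials in $\chi_1$ and the coefficients of $\xi^0$. By (7.3), up to $\approx$, $\zeta$ commutes with $U$ and anticommutes with $\chi_1(t)$.

Let $\nabla'=[Q-\eta_1\chi_1,\cdot\,]$. Then $(U^*\nabla'U)'=U^*\chi_1\zeta U\approx\chi_1(t)\zeta(t)$, and therefore
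$$\nabla'\chi_1(t)=[\chi_1(t),U^*\nabla'U]\approx\int_0^t\{\chi_1(t),\chi_1(s)\}\zeta(s)\,ds.$$
Add the remaining term $\eta_1\{\chi_1,\chi_1(t)\}$ and use (7.1):
$$\nabla\chi_1(t)\approx R(t)\eta_1+\int_0^tR(t-s)\zeta(s)\,ds.\tag{7.4}$$

**Step 3: the covariance of $\zeta$.** We have $\zeta(s)=\gamma\sum_BJ_{1B}\nabla\hat\chi_B^0(s)$. In $\langle\zeta(s),\zeta(s')\rangle$ apply
$$\mathbb E[J_{1B}J_{1B'}f]=\delta_{BB'}\mathbb Ef+\mathbb E\,\partial_{1B}\partial_{1B'}f.$$
The derivatives act only on the factors $y$, and they supply a factor $\gamma^2$. So the second term contributes an average over $B,B'$ of quantities that Lemma 6.1, with roots $B\cup B'$, bounds uniformly.

If $B\cap B'=\emptyset$, the trace over the $\eta$'s forces a path from $B$ to $B'$, so the quantity is $O(1/N)$. Overlapping pairs form a fraction $O(1/N)$. Hence, with $B=\{2,\dots,q\}$,
$$\langle\zeta(s),\zeta(s')\rangle=\langle\nabla\chi_B^0(s),\nabla\chi_B^0(s')\rangle+o(1).$$
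The sequences in $\nabla\chi_B(s)-\nabla\chi_B^0(s)$ join $B$ to the index $1$, which we may take as a further root. Using this, the Leibniz rule and (6.4),
$$\nabla\chi_B^0(s)\approx\nabla\chi_B(s)\approx\sum_{k\in B}\pm(\nabla\chi_k(s))\,\chi_{B\setminus k}(s).$$
In the inner product, the terms with $k\ne k'$ are $O(1/N)$, because the $\eta$'s force a path from $k$ to $k'$. To each of the $q-1$ diagonal terms apply (7.2) $q-2$ times. This gives
$$2\langle\zeta(s),\zeta(s')\rangle=(q-1)W(s-s')^{q-2}\bar F_N(s,s')+o(1).$$
Finally, $2\langle\eta_1,\eta_1\rangle=1$ and $\langle\eta_1,\zeta\rangle=0$. The lemma follows from (7.4). ∎

*Proof of Theorem 3(a).* By Lemma 7.1, $(\bar F_N)$ is a normal family on $\Omega^2$. The functions $R,W$ are real analytic by Proposition 6.2. By Lemma 7.2, every limit point satisfies (1.1) near the origin, and hence on $[-T,T]^2$.

Since $|R|,|W|\le1$, Volterra iteration shows that (1.1) has a unique continuous solution, with $|F(t,t')|\le e^{C(t+t')}$ for $t,t'\ge0$. Thus $\tilde F_N\to F$ in $L^2$. By (6.3), $F_N\to F$ in $L^1$. ∎

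## 8. The Lyapunov exponent

The functions $R$ and $W$ are the Fourier transforms of $\mu$ and of the measure $w$ in (2.1). For $\operatorname{Re}\lambda>0$ define, on $L^2(\mathbb R)$,
$$r_\lambda(\omega)=u(\tfrac\lambda2-i\omega)\,u(\tfrac\lambda2+i\omega),\qquad Pf=\sqrt{q-1}\;w^{*(q-2)/2}*f,\qquad K_\lambda=P\circ r_\lambda\circ P.$$
For real $\lambda$ we have $r_\lambda>0$, so $K_\lambda$ is positive semidefinite and preserves nonnegative functions. In that case put $\kappa(\lambda)=\|K_\lambda\|$.

**Lemma 8.1.** $K_\lambda$ is compact, and $\liminf_{\lambda\downarrow0}\kappa(\lambda)\ge q-1$.

The formal eigenvalue $q-1$ at $\lambda=0$ is known in physics; see [GK].

*Proof.* By (2.2), $\operatorname{Re}u=|u|^2\operatorname{Re}(z+\sigma)$. Hence $\operatorname{Re}u\operatorname{Re}\sigma\le1$. These real parts are Poisson integrals, so $\mu(I)\nu(I)\le C|I|^2$ for every interval $I$.

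Take $I=[E-\delta,E+\delta]$ with $\delta\le1$. By (2.1),
$$w(I)\,w^{*(q-1)}(I)\le C\delta^2e^{-\beta|E|}.$$
Integrating over $E$ and using Plancherel's theorem gives $\int(\frac{\sin\delta t}{\delta t})^2W(t)^q\,dt\le C$. Since $W$ is real and $q$ is even, $W\in L^q$. Being uniformly continuous, $W$ vanishes at infinity. So does $r_\lambda$, and therefore $K_\lambda$ is compact.

Next we show that $\mu$ has a density. Since $W^{q-1}\in L^2$, $\nu$ has one. The boundary value $r_0=\lim_{\lambda\downarrow0}r_\lambda$ exists and is positive almost everywhere, and the absolutely continuous part of $\mu$ is $r_0\nu\ne0$.

As $w$ is even, $w*w$ therefore dominates a positive multiple of Lebesgue measure near $0$. The same holds for $w^{*(q-2)}$. So the density of $\nu$ is bounded below near each point of $\operatorname{supp}\mu$. Near the corresponding boundary point, $\operatorname{Re}\sigma$ is bounded below and $u$ is bounded. Thus $\mu$ is absolutely continuous, and $w=r_0\,w^{*(q-1)}$.

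Take $h=Pw$. It lies in $L^2$ because $W\in L^q$, and $\|h\|^2=(q-1)\int w\cdot w^{*(q-1)}$. By Fatou's lemma,
$$\liminf_{\lambda\downarrow0}\,(h,K_\lambda h)\ge(q-1)^2\int r_0\,(w^{*(q-1)})^2=(q-1)\|h\|^2.\qquad∎$$

### 8.1 Exponential growth

For real $\lambda>0$ and real $v$,
$$|r_{\lambda+iv}(\omega)|^2=r_\lambda(\omega-v/2)\,r_\lambda(\omega+v/2).$$
Since $P$ commutes with translations, Cauchy–Schwarz gives $\|K_{\lambda+iv}\|\le\kappa(\lambda)$. By the three-lines theorem, $\log\kappa$ is convex. It tends to $-\infty$ as $\lambda\to\infty$, so its one-sided derivatives are strictly negative. By Lemma 8.1 there is a unique $\lambda_L>0$ with $\kappa(\lambda_L)=1$. Moreover, $1-\kappa(\lambda)\asymp\lambda-\lambda_L$ as $\lambda\downarrow\lambda_L$.

For $v\ne0$, the operator $1-K_{\lambda_L+iv}$ is invertible. Otherwise there is a fixed vector $h\ne0$, and equality holds in Cauchy–Schwarz. Then $r_{\lambda_L}(\omega-v/2)=r_{\lambda_L}(\omega+v/2)$ on $\{Ph\ne0\}$, a set of positive measure. By analyticity $r_{\lambda_L}$ would be periodic. This is impossible, since it is positive and vanishes at infinity.

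For large $\operatorname{Re}\lambda$ set
$$f_\lambda(\omega)=\int_0^\infty\!\!\int_0^\infty e^{-\lambda(t+t')/2+i\omega(t-t')}F(t,t')\,dt\,dt'.$$
Equation (1.1) becomes $f_\lambda=r_\lambda(1+P^2f_\lambda)$. In particular $f_\lambda\in L^1\cap L^2$. Let $\psi_\lambda$ be $P$ applied to the function $r_\lambda$. Fourier inversion gives
$$\int_0^\infty e^{-\lambda t}\big(F(t,t)-R(t)^2\big)dt=\mathcal B(\lambda):=\frac1{2\pi}\int\psi_\lambda\cdot(1-K_\lambda)^{-1}\psi_\lambda\,d\omega.$$
By the analytic Fredholm theorem, $\mathcal B$ is meromorphic in $\operatorname{Re}\lambda>0$.

By (2.2), $|u(z)|\le C_\delta/(1+|z|)$ for $\operatorname{Re}z\ge\delta$. So $\|r_\lambda\|_\infty$ and $\|r_\lambda\|_2$ are $O(|\operatorname{Im}\lambda|^{-1})$, uniformly for $\operatorname{Re}\lambda\ge2\delta$. In that half-plane $\mathcal B$ thus has finitely many poles, and $\mathcal B=O(|\operatorname{Im}\lambda|^{-2})$ at infinity. Its only possible pole with $\operatorname{Re}\lambda\ge\lambda_L$ is $\lambda_L$.

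For real $\lambda>\lambda_L$, let $h_\lambda\ge0$ be a unit top eigenvector of $K_\lambda$. Then
$$\frac{(h_\lambda,\psi_\lambda)^2}{1-\kappa(\lambda)}\le2\pi\mathcal B(\lambda)\le\frac{\|\psi_\lambda\|^2}{1-\kappa(\lambda)}.$$
By compactness, along a sequence $\lambda\downarrow\lambda_L$ the vectors $h_\lambda$ converge to a nonnegative unit fixed vector $h$ of $K_{\lambda_L}$. For this vector, $(h,\psi_{\lambda_L})=\int r_{\lambda_L}Ph>0$. So $\lambda_L$ is a simple pole with positive residue. Shifting the contour of Laplace inversion past it, and using $R^2\le1$, gives the asymptotics in Theorem 3(b).

### 8.2 The upper bound

We put the argument of [MSS] in the form of a sum rule; compare [MLD]. Let $\Xi=\sum_i\chi_iy\chi_i$ and
$$A(t)=\frac1N\sum_{i,j}\mathbb E\operatorname{tr}[(y\chi_i(t)\chi_j)^2],\qquad T(t)=\frac1N\mathbb E\operatorname{tr}[\Xi(t)\Xi].$$
Then $\bar F_N(t,t)=2\operatorname{Re}A(t)+2T(t)$ and $\bar F_N(0,0)=1$. The function $T$ is even, and $T(t)\le T(0)$.

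Expand $A$ over four eigenvalues $E_1,\dots,E_4$ of $H$, and put $\omega=E_1-E_2+E_3-E_4$. The thermal weight is proportional to $e^{-\beta\sum E_l/4}e^{-\beta\omega/4}$. So
$$A(t)=\int e^{i\omega t-\beta\omega/4}\,d\alpha(\omega)$$
for a complex measure $\alpha$. A cyclic shift of the four eigenvalues, with $i\leftrightarrow j$, shows that $\alpha$ is even. Reversing their order then shows that $\alpha$ is real. Thus
$$\operatorname{Re}A(t)=\int\cos(\omega t)\cosh\frac{\beta\omega}4\,d\alpha,\qquad\operatorname{Im}A'(0)=-\int\omega\sinh\frac{\beta\omega}4\,d\alpha.$$
With $L=\beta/2\pi$, we have
$$\int_0^\infty(1-\cos\omega t)\frac{\cosh(t/L)}{\sinh^2(t/L)}\,dt=\frac{\beta L}4\,\omega\tanh\frac{\beta\omega}4.$$
It follows that
$$\int_0^\infty(\bar F_N(t,t)-1)\frac{\cosh(t/L)}{\sinh^2(t/L)}\,dt\le\frac{\beta L}2\operatorname{Im}A'(0).\tag{8.1}$$

The right side is bounded in $N$. Indeed,
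$$\operatorname{Im}A(t)=\frac1{2iN}\sum_{i,j}\big\langle\{\chi_i(t),\chi_j\},[\chi_i(t),\chi_j]\big\rangle.$$
At $t=0$, each summand with $i=j$ has bounded derivative. For $i\ne j$ the derivative is $\langle\{\mathcal L\chi_i,\chi_j\},[\chi_i,\chi_j]\rangle$. This involves only sets containing both $i$ and $j$, so it is $O(1/N)$ by Lemma 6.1.

By evenness and Lemma 7.1, $|\bar F_N(t,t)-1|\le Ct^2$ on $[0,1]$. Since $\bar F_N(t,t)\ge0$, Fatou's lemma and (8.1) give
$$\int_1^\infty F(t,t)e^{-2\pi t/\beta}\,dt<\infty.$$
Hence $\lambda_L<2\pi/\beta$. This completes the proof of Theorem 3(b).

### 8.3 Saturation

For real $\lambda$ and every nonzero real $f\in C_c(\mathbb R)$,
$$\kappa(\lambda)=\|r_\lambda^{1/2}P^2r_\lambda^{1/2}\|\ge\frac{(f,P^2f)}{\int f^2/r_\lambda}.$$
Fix $0<x<1$. Take $\lambda=x/L$ and the test function $f(L\,\cdot)$. The powers of $L$ cancel, because $2\Delta(q-2)=4a$. By Proposition 4.1, $\tilde u\to u_c$ locally uniformly, and $g(\pi+it)\to b(2\cosh\frac t2)^{-2\Delta}$ boundedly. Hence
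$$\liminf_{\beta\to\infty}\kappa(x/L)\ge\frac{(f,P_c^2f)}{\int f^2\,|u_c(x/2+i\omega)|^{-2}\,d\omega},\tag{8.2}$$
where $P_c^2$ is the Fourier multiplier $(q-1)b^{q-2}(2\cosh\frac t2)^{-4a}$.

We now use the conformal eigenfunction of [K, MS]. The Fourier transform of $(2\cosh\frac t2)^{-2r}$ is $\varphi_r(\omega)=|\Gamma(r+i\omega)|^2/\Gamma(2r)$. By truncation, (8.2) holds for $f=\varphi_{\Delta+x/2}$. For this function,
$$P_c^2f=(q-1)b^{q-2}\varphi_{1-\Delta+x/2}.$$
The formula for $u_c$ and (3.1) then give
$$|u_c(x/2+i\omega)|^2\,P_c^2f=k(x)f,\qquad k(x)=(q-1)\frac{\Gamma(2-2\Delta)\,\Gamma(2\Delta+x)}{\Gamma(2\Delta)\,\Gamma(2-2\Delta+x)}.$$
So the right side of (8.2) equals $k(x)$.

The function $k$ is strictly decreasing, and $k(1)=(q-1)\Delta/(1-\Delta)=1$. Thus $\kappa(x/L)>1$ for all large $\beta$, which means $\lambda_L>2\pi x/\beta$. Since $x<1$ was arbitrary and $\lambda_L<2\pi/\beta$, Theorem 3(c) follows. ∎
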